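\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\bF{\mathbb{F}}
\def\Pb{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}

\title{Ramsey lower bounds from the polynomial Freiman--Ruzsa theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $R(\ell,C\ell)\geq \big(cC/(\log C\log\log C)\big)^{\ell}$ for an absolute constant $c>0$, whenever $C\geq 4$ and $\ell\geq\log C$. For large $C$, this nearly squares the bounds coming from random geometric graphs and sharpens Brada\v{c}'s bound $C^{(1-o(1))\ell}$. The base is within a factor $O(\log C\log\log C)$ of the Erd\H{o}s--Szekeres upper bound. We use Brada\v{c}'s coloring, and control its cliques through the polynomial Freiman--Ruzsa theorem. We also give an elementary explicit bound, which beats that of Erd\H{o}s exponentially for every $C>1$.
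\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \textit{Ramsey number} $R(\ell,k)$ is the least $n$ for which one cannot color the edges of $K_n$ red and blue without creating a red $K_\ell$ or a blue $K_k$. We study the regime $k=C\ell$, with $C\ell$ rounded up if necessary. In this regime, the theorem of Erd\H{o}s and Szekeres \cite{ES35} gives $R(\ell,C\ell)\leq (e(C+1))^\ell$. Campos, Griffiths, Morris and Sahasrabudhe \cite{CGMS} improved their bound exponentially, but the best known base is still of order $C$. We refer to the survey of Morris \cite{Mor26} for these developments.

In the other direction, the random coloring of Erd\H{o}s \cite{Erd47} shows that $R(\ell,C\ell)\geq (p_C^{-1/2}-o(1))^\ell$, where $p_C\in(0,1/2]$ is defined by $(1-p_C)^C=p_C$. For large $C$, this base has order $\sqrt{C/\log C}$. Ma, Shen and Xie \cite{MSX25} were the first to improve it: using random points on a sphere, they obtained the base $p_C^{-1/2}+\eps(C)$ for every $C>1$. Hunter, Milojevi\'c and Sudakov \cite{HMS} found a shorter proof based on Gaussian vectors, and reached the base $e^{1/24}p_C^{-1/2}$ for large $C$. Their estimates were refined by Lin and Niu \cite{LN26}.

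Brada\v{c} \cite{Bra26} then introduced an algebraic coloring, with which he determined $R(\ell,k)$ for fixed $\ell$ up to polylogarithmic factors. In our regime, he obtained the base $2^{1-1/(2C)}$ for every $C>1$, and the base $C^{1-o(1)}$ as $C\to\infty$. For fixed $\ell\geq5$, the power of the logarithm was subsequently settled by OpenAI \cite{OAI}, who proved that $R(\ell,k)=k^{\ell-1}/(\log k)^{\ell-2+o(1)}$. That result requires $k$ to be sufficiently large in terms of $\ell$, and does not apply when $k=C\ell$. Our main theorem is a bound of similar strength in the linear regime. All logarithms are in base $2$, unless written as $\ln$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $C\geq4$ and every integer $\ell\geq\log C$,
\[R(\ell,C\ell)\geq\Big(\frac{c\,C}{\log C\,\log\log C}\Big)^{\ell}.\]
\end{theorem}

As $C\to\infty$, this base has order $p_C^{-1}/\log\log C$, whereas the bases in \cite{MSX25,HMS,LN26} have order $p_C^{-1/2}$. Since $c$ is small, Theorem~\ref{thm:main} is only of interest for large $C$. We complement it with an explicit bound, obtained by optimizing the first moment calculation for Brada\v{c}'s coloring.

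\begin{theorem}\label{thm:explicit}
Let $q$ be a prime power and let $C_q=\log q/\log\frac{q}{q-1}$. For every fixed $C>1$, as $\ell\to\infty$,
\[R(\ell,C\ell)\geq\big(q^{1-C_q/(2C)}-o(1)\big)^{\ell}.\]
Moreover, for every $C>1$ there is a prime power $q$ with $q^{1-C_q/(2C)}>p_C^{-1/2}$.
\end{theorem}

Thus, Theorem~\ref{thm:explicit} implies the main theorem of \cite{MSX25,HMS} with an explicit $\eps(C)$. The case $q=2$ is Brada\v{c}'s bound $2^{1-1/(2C)}$, and $q=3$ is strictly better for all $C\geq2.82$. For $1<C\leq2.81$ we recover his bound but do not improve it. Some rounded values of the bases are listed below. We omit the gains $\eps(C)$ of \cite{MSX25,HMS,LN26}, for which we know no numerical values at these $C$.
\[
\begin{array}{l|ccccc}
C&3&5&10&20&100\\ \hline
p_C^{-1/2}&1.77&2.02&2.46&3.07&5.47\\
2^{1-1/(2C)}&1.78&1.87&1.93&1.97&1.99\\
\text{Theorem~\ref{thm:explicit}}&1.83&2.23&2.86&3.79&8.82\\
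\text{choice of }q&3&3&4&7&16
\end{array}
\]
For large $C$, the best base in Theorem~\ref{thm:explicit} has order $C/(\log C)^2$. Theorem~\ref{thm:main} therefore gains an unbounded factor in the base over the direct first moment calculation.

\subsection{The random inner product coloring}

Let $q$ be a prime power, let $V=\bF_q^d$ carry the standard bilinear form $\langle\cdot,\cdot\rangle$, and put $L=d\log q$, so that $|V|=2^L$. The following is a randomly sampled version of the construction in \cite{Bra26}.

\begin{definition}\label{def:coloring}
Give the vertices $i\in[n]$ independent labels $(x_i,y_i)$, each uniform among the pairs in $V\times V$ with $\langle x,y\rangle\neq0$. In the coloring $\chi(n,d,q)$, an edge $ij$ with $i<j$ is red if $\langle x_i,y_j\rangle=0$, and blue otherwise.
\end{definition}

As observed in \cite{Bra26}, this coloring never contains a red $K_{d+1}$. Indeed, on a red clique the matrix $(\langle x_i,y_j\rangle)_{i,j}$ is triangular with nonzero diagonal, while its rank is at most $d$.

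To study the other color, call $z=((x_1,y_1),\dots,(x_m,y_m))$ a \textit{blue sequence} if $\langle x_i,y_j\rangle\neq0$ for all $i\leq j$. Subsequences of blue sequences are blue. We say that $z$ \textit{appears} if it is a subsequence of the list of labels of $1,\dots,n$. The labels of any blue clique form a blue sequence that appears. There are $(q^d-1)(q^d-q^{d-1})\geq2^{2L}/4$ possible labels, so a fixed sequence $z$ of length $m$ satisfies
\begin{equation}\label{eq:appear}
\Pb[z\text{ appears}]\leq\big(4n\,2^{-2L}\big)^m.
\end{equation}

\subsection{Applying the coloring to Ramsey numbers}

In a binomial random coloring with red density $1/q$ and $2^{\Theta(L)}$ vertices, the largest blue clique has order $qL$. We show that $\chi(n,d,q)$ exceeds this by at most a factor $O(\log\log q)$.

\begin{proposition}\label{prop:blue}
There are absolute constants $K\geq2$ and $q_0\geq128$ with the following property. If $q\geq q_0$ is a power of two, $d\geq\log q$ and $n=(q/64)^d$, then with probability at least $1/2$, every blue clique of $\chi(n,d,q)$ has fewer than $KqL\log\log q$ vertices.
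\end{proposition}

Let us explain informally where the difficulty lies. A direct count shows that there are at most $2^{Lm+O(qL^2)}$ blue sequences of length $m$, up to a factor $q^{O(m)}$. For $n=2^{L-6d}$, the union bound based on (\ref{eq:appear}) then succeeds once $m$ is a large multiple of $qL^2/d=qL\log q$. The excess $qL^2$ comes from about $qL$ terms that can be chosen almost freely, and these can make up for a long run of terms that would never appear on its own.

We therefore apply the union bound to subsequences. Suppose that a blue sequence appears and belongs to a fixed family with excess $O(qL\delta)$. We show that, after deleting $O(qL)$ terms, it belongs to a fixed family with half the excess. About $\log\log q$ rounds bring $\delta$ from $L$ down to $d$, and then the union bound succeeds for $m=O(qL)$.

Several ideas here come from earlier work. The distinction between terms that shrink a candidate set and terms with few possible values goes back to Alon and R\"odl \cite{AR05}, and is the basis of the count in \cite{Bra26}. The plan of repeatedly replacing the description of a subsequence by a shorter one is due to OpenAI \cite{OAI}, as is the use of test vectors drawn cheaply from an already described set. Their descriptions rely on incidence geometry in fixed dimension over a large prime field, and they keep a constant fraction of the sequence in each round. What is new here is a description that works uniformly in the dimension, obtained from the polynomial Freiman--Ruzsa theorem, and a deletion procedure that loses only $O(qL)$ terms per round. A link between Freiman--Ruzsa statements and biased inner products was previously exploited by Ben-Sasson, Lovett and Ron-Zewi \cite{BLR14}.

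\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:blue}.]
Put $c=1/(2Kq_0)$ and $Q=C/(K\log C\log\log C)$. The claimed bound is $(Q/(2q_0))^\ell$, so we may assume that $Q\geq2q_0$. Let $q$ be the power of two in $(Q/2,Q]$ and let $d=\ell-1$. Since $q\leq C/2$, we have $d\geq\log q$. Also,
\[KqL\log\log q=Kqd\log q\log\log q\leq Cd.\]
Hence some outcome of $\chi((q/64)^d,d,q)$ has no red $K_\ell$ and no blue clique on $C\ell$ or more vertices. Using $q\leq2^\ell$, we conclude that $R(\ell,C\ell)>(q/64)^{\ell-1}\geq(q/128)^\ell\geq(Q/256)^\ell$, which suffices as $q_0\geq128$.
\end{proof}

\paragraph{Organization.} Section~\ref{sec:prelims} states the tools we need from Fourier analysis and additive combinatorics, with proofs deferred to Appendix~\ref{sec:appendix_1}. In Section~\ref{sec:reduced}, we derive Proposition~\ref{prop:blue} from a container statement for a special class of blue sequences. The containers are constructed in Section~\ref{sec:containers}. Theorem~\ref{thm:explicit} is proved in Appendix~\ref{sec:appendix_2}.

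\section{Preliminaries}\label{sec:prelims}

For $x\in V$ and $U\subseteq V$, write
\[x^\perp=\{v\in V:\langle x,v\rangle=0\}\quad\text{and}\quad N(U)=\{v\in V:\langle u,v\rangle\neq0\text{ for all }u\in U\}.\]
A typical vector is orthogonal to about a $1/q$ fraction of a given large set $B\subseteq V$. For $\eta\in(0,1)$, we collect the vectors that fall short of this in the set
\[S_\eta(B)=\big\{x\in V:|B\cap x^\perp|<(1-\eta)|B|/q\big\}.\]
We abbreviate $S(B)=S_{1/2}(B)$, and say that $x$ \textit{cuts} $B$ if $x\notin S(B)$. In that case,
\begin{equation}\label{eq:cut}
|B\setminus x^\perp|\leq\Big(1-\frac1{2q}\Big)|B|\leq2^{-1/(2q)}|B|.
\end{equation}

The first part of the next lemma is a standard mixing estimate. The second says that when this estimate is nearly attained, $B$ has large \textit{additive energy} $E(B)=|\{(b_1,b_2,b_3,b_4)\in B^4:b_1+b_2=b_3+b_4\}|$.

\begin{lemma}\label{lemma:fourier}
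For every $B\subseteq V$ and $\eta\in(0,1)$,
\[|S_\eta(B)||B|\leq\eta^{-2}q^22^L\quad\text{and}\quad E(B)\geq\frac{|S(B)||B|}{16q^42^L}\,|B|^3.\]
\end{lemma}

To pass from energy to structure, we use two known theorems.

\begin{theorem}[Balog--Szemer\'edi--Gowers, see {\cite[Section 2.5]{TV06}}]\label{thm:bsg}
There is an absolute constant $c_1>0$ such that the following holds. If $M\geq2$ and $B$ is a finite nonempty subset of an abelian group with $E(B)\geq|B|^3/M$, then some $B'\subseteq B$ satisfies $|B'|\geq M^{-c_1}|B|$ and $|B'-B'|\leq M^{c_1}|B'|$.
\end{theorem}

\begin{theorem}[Gowers, Green, Manners and Tao {\cite[Theorem 1.2]{GGMT}}]\label{thm:pfr}
If a nonempty set $A\subseteq\bF_2^L$ satisfies $|A+A|\leq M|A|$, then $A$ is covered by at most $2M^{12}$ cosets of a subgroup of size at most $|A|$.
\end{theorem}

When $q$ is a power of two, the additive group of $V$ is $\bF_2^L$, so Theorem~\ref{thm:pfr} applies with an exponent independent of $q$. From now on, a \textit{coset} is a coset of an additive subgroup of $V$, which need not be $\bF_q$-linear.

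\begin{lemma}\label{lemma:structure}
There is a positive integer $K_0$ such that the following holds whenever $q\geq4$ is a power of two and $\delta\geq\log q$. If $B\subseteq V$ satisfies $|S(B)||B|\geq2^{L-\delta}$, then there is a coset $H$ with $|H|\leq|B|$ and $|B\cap H|\geq2^{-K_0\delta}|B|$.
\end{lemma}

\section{Reduced sequences}\label{sec:reduced}

In this section and the next, $q\geq q_0$ is a power of two, where $q_0$ is a sufficiently large absolute constant, and $d\geq\log q$. We only consider blue sequences of length at most $m_0=q^2d$. The following consequences of these assumptions will be used freely:
\[L/d=\log q\leq d,\qquad L\leq2^d,\qquad 2qL\leq m_0\leq2^{3d}.\]
Since $4q^2\leq2^{3d}$, Lemma~\ref{lemma:fourier} also gives
\begin{equation}\label{eq:mixing}
|S(B)||B|\leq2^{L+3d}\quad\text{for all }B\subseteq V.
\end{equation}

Given a blue sequence $((x_1,y_1),\dots,(x_m,y_m))$, define
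\[A_j=N(\{y_i:i>j\})\quad\text{and}\quad B_j=N(\{x_i:i<j\}).\]
The sets $A_j$ increase with $j$, the sets $B_j$ decrease, and $(x_j,y_j)\in A_j\times B_j$. Crucially, $A_j$ and $B_j$ do not depend on the $j$-th term.

\begin{definition}\label{def:reduced}
The $j$-th term of a blue sequence is \textit{$\delta$-predictable} if one of the three sets
\[A_j\times B_j,\qquad S(B_j)\times B_j,\qquad A_j\times S(A_j)\]
contains it and has at most $2^{L-\delta}$ elements. A blue sequence is \textit{$\delta$-reduced} if it has no $\delta$-predictable term.
\end{definition}

Put $K_1=4K_0+33$. A \textit{$\delta$-container} is a union of at most $2L/\delta$ boxes $X\times Y\subseteq V\times V$, each of size at most $2^{L+K_1\delta}$. A sequence \textit{lies in} a container if all of its terms do. The following proposition, proved in Section~\ref{sec:containers}, is our main tool.

\begin{proposition}\label{prop:containers}
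For every $\delta\in[d,L]$ there is a family $\cF_\delta$ of at most $2^{K_1qL\delta}$ $\delta$-containers such that, for every $\delta$-reduced blue sequence, some member of $\cF_\delta$ contains all but at most $5qL$ of its terms.
\end{proposition}

Containers are useful because few blue sequences lie in each of them.

\begin{lemma}\label{lemma:counting}
For $\delta\in[d,L]$, at most $2^{(L+4d)m+6K_1^2qL\delta}$ blue sequences of length $m$ lie in a given $\delta$-container.
\end{lemma}
\begin{proof}
Let the container consist of $T\leq2L/\delta\leq2d$ boxes, and assign each term of the sequence to a box containing it. Consider a term $(x,y)$ assigned to $X\times Y$. Let $Y'$ be the set of vectors in $Y$ that are not orthogonal to $x_i$ for any earlier term $(x_i,y_i)$ assigned to the same box. Since the sequence is blue, $(x,y)\in X\times Y'$. Call the term \textit{free} if $|X||Y'|>2^L$ and $x$ cuts $Y'$. By (\ref{eq:cut}), each box receives at most $2qK_1\delta+1\leq3qK_1\delta$ free terms, so there are at most $6K_1qL$ free terms in total.

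There are at most $(2T)^m\leq2^{dm}$ ways to specify the box of each term and whether it is free. Having done so, choose the terms in order, noting that $Y'$ is determined by the earlier choices. A free term has at most $2^{L+K_1\delta}$ possible values. For any other term, either $|X||Y'|\leq2^L$ or the term belongs to $S(Y')\times Y'$, so by (\ref{eq:mixing}) it has at most $2^{L+3d}$ possible values. Multiplying these estimates gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blue} based on Proposition~\ref{prop:containers}.]
Put $r=\lfloor\log\log q\rfloor$ and $\delta_i=2^{-i}L$ for $0\leq i\leq r$, so that $d\leq\delta_r<2d$. Also, put $h=14K_1^2qL$. For $1\leq i\leq r$, let $\cB_i$ be the set of blue sequences that lie in a member of $\cF_{\delta_i}$. Let $\cB_0$ be the set of all blue sequences, each of which lies in the $\delta_0$-container $V\times V$. Every $\cB_i$ is closed under deleting terms. By Proposition~\ref{prop:containers} and Lemma~\ref{lemma:counting}, the number of sequences of length $m$ in $\cB_i$ is at most
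\begin{equation}\label{eq:count}
2^{(L+4d)m+7K_1^2qL\delta_i}=2^{(L+4d)m+h\delta_i/2}.
\end{equation}

We now define the sequences to which the union bound is applied. For $1\leq i\leq r$, let $\cD_i$ consist of those sequences in $\cB_{i-1}$ from which one can delete $h$ terms one after another, so that each deleted term is $\delta_i$-predictable in the sequence present at that moment. To count them, we undo the deletions. A deleted term has at most $m_0$ possible positions. Its position and the remaining terms determine the three sets of Definition~\ref{def:reduced}, so it has at most $3\cdot2^{L-\delta_i}$ possible values. The sequence left after all $h$ deletions belongs to $\cB_{i-1}$. Hence the number of sequences of length $m$ in $\cD_i$ is at most
\[2^{(L+4d)(m-h)+h\delta_{i-1}/2}\cdot\big(3m_02^{L-\delta_i}\big)^h\leq2^{(L+4d)m},\]
where we used $\delta_{i-1}=2\delta_i$ and $3m_0\leq2^{4d}$. Finally, let $\cD_{r+1}$ consist of the sequences in $\cB_r$ of length exactly $h$. By (\ref{eq:count}), there are at most $2^{(L+5d)h}$ of them.

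Thus, each of $\cD_1,\dots,\cD_{r+1}$ has at most $2^{(L+5d)m}$ members of length $m$, and none of length less than $h$. These families do not depend on the random labels. Since $n=2^{L-6d}$, by (\ref{eq:appear}) the probability that a member of one of them appears is at most
\[(r+1)\sum_{m\geq h}2^{(L+5d)m}\,2^{-(L+6d-2)m}\leq(r+1)2^{1-h}<\frac12.\]
Fix an outcome in which no such member appears.

Let $k=(r+1)(h+5qL)$ and $K=28K_1^2+10$. Then $k\leq KqL\log\log q\leq m_0$, as $q_0$ is large. Suppose that there is a blue clique on $k$ vertices, and let $z^{(0)}\in\cB_0$ be its sequence of labels. Given a subsequence $z^{(i-1)}\in\cB_{i-1}$ of $z^{(0)}$, where $1\leq i\leq r$, delete $\delta_i$-predictable terms one at a time for as long as there are any. Since $z^{(i-1)}$ appears, it is not in $\cD_i$, so we stop after fewer than $h$ deletions. What remains is $\delta_i$-reduced. By Proposition~\ref{prop:containers}, deleting at most $5qL$ further terms leaves a sequence $z^{(i)}\in\cB_i$.

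The last sequence $z^{(r)}$ has at least $k-r(h+5qL)\geq h$ terms. Its first $h$ terms form a member of $\cD_{r+1}$ that appears, which is a contradiction.
\end{proof}

\section{Building the containers}\label{sec:containers}

In this section we fix $\delta\in[d,L]$ and prove Proposition~\ref{prop:containers}. Every vector of $B_j$ is non-orthogonal to all of $x_1,\dots,x_{j-1}$. So, we can confine these terms to a small set by listing suitable test vectors from $B_j$. About $qL$ tests are needed, and naming an arbitrary vector costs $L$ bits, which would bring back the excess $qL^2$. However, in a reduced sequence most of the sets $B_j$ are dense in some coset. After naming the coset, we will be able to name each test with only $O(\delta)$ bits.

Call a set \textit{simple} if it equals $N(U)$ for some $U\subseteq V$ with $|U|\leq m_0$. All the sets $A_j$ and $B_j$ are simple, and there are at most $(2^L+1)^{m_0}\leq2^{2Lm_0}$ simple sets. We first choose a small supply of test vectors in each coset.

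\begin{lemma}\label{lemma:net}
Every coset $H$ has a subset $H^*$ of size at most $2^{(K_0+5)\delta}$ with the following property. If $P$ and $X$ are simple and $|(H\cap P)\setminus S(X)|\geq2^{-K_0\delta-1}|H|$, then some vector of $H^*\cap P$ cuts $X$.
\end{lemma}
\begin{proof}
Form $H^*$ from $M=\lceil2^{K_0\delta+3}Lm_0\rceil$ independent uniform elements of $H$, and note that $M\leq2^{K_0\delta+4d+4}\leq2^{(K_0+5)\delta}$. For a given pair $(P,X)$ as in the statement, $H^*$ misses $P\setminus S(X)$ with probability at most $\exp(-2^{-K_0\delta-1}M)\leq e^{-4Lm_0}$. There are at most $2^{4Lm_0}$ pairs, so some choice of $H^*$ works for all of them.
\end{proof}

Fix such a set $H^*$ for every coset $H$. A \textit{code of length $T$} consists of cosets $H_1,\dots,H_T$ and sets $U_t\subseteq H_t^*$ with $\sum_t|U_t|\leq2qL$. Its \textit{output} is the list of sets $X_t=N(U_1\cup\dots\cup U_t)$ for $1\leq t\leq T$.

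\begin{lemma}\label{lemma:codes}
For each $T\leq2L/\delta$, there are at most $2^{(2K_0+16)qL\delta}$ codes of length $T$.
\end{lemma}
\begin{proof}
A coset is determined by one of its points and $L$ generators of the subgroup, so there are at most $2^{2L^2}$ cosets. Since $(L/\delta)^2\leq(\log q)^2\leq q$, the number of choices for $H_1,\dots,H_T$ is at most $2^{4L^3/\delta}\leq2^{4qL\delta}$. The sets $U_t$ can be recorded by $2qL$ symbols, each of which is either blank or a pair $(t,u)$ with $u\in H_t^*$. As $T\leq2d$, a symbol has at most $T2^{(K_0+5)\delta}+1\leq2^{(K_0+6)\delta}$ possible values. The bound follows.
\end{proof}

A single code can handle a whole chain of sets, because tests chosen from a smaller set remain valid for the larger ones.

\begin{lemma}\label{lemma:chain}
Let $P_1\subseteq\dots\subseteq P_T$ be simple sets with $|S(P_t)||P_t|\geq2^{L-\delta}$ for all $t$. Then there is a code of length $T$ whose output satisfies, for all $t$,
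\[N(P_t)\subseteq X_t\quad\text{and}\quad|X_t||P_t|\leq2^{L+(K_0+4)\delta}.\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:structure}, there are cosets $H_t$ with
\begin{equation}\label{eq:dense}
|H_t\cap P_t|\geq2^{-K_0\delta}|P_t|\geq2^{-K_0\delta}|H_t|.
\end{equation}
We build $U_1,\dots,U_T$ in this order. At any moment, let $X=N(U)$, where $U$ is the set of all vectors chosen so far. In stage $t$, as long as
\begin{equation}\label{eq:continue}
|X||H_t\cap P_t|>2^{L+3d+1},
\end{equation}
we add to $U_t$ a vector of $H_t^*\cap P_t$ that cuts $X$.

Let us check that this is always possible. Condition (\ref{eq:continue}) forces $|X|>2$. If $g$ vectors have been chosen, then $|X|\leq2^{L-g/(2q)}$ by (\ref{eq:cut}), and so $g<2qL$. In particular, $X$ is simple, and the process chooses at most $2qL$ vectors in total. Next, (\ref{eq:mixing}) and (\ref{eq:continue}) give $|S(X)|<|H_t\cap P_t|/2$. Together with (\ref{eq:dense}), this shows that $|(H_t\cap P_t)\setminus S(X)|\geq2^{-K_0\delta-1}|H_t|$, and Lemma~\ref{lemma:net} provides the required vector.

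At the end of stage $t$, we have $X=X_t$ and (\ref{eq:continue}) fails. By (\ref{eq:dense}), it follows that $|X_t||P_t|\leq2^{L+3d+1+K_0\delta}\leq2^{L+(K_0+4)\delta}$. Finally, $U_1\cup\dots\cup U_t\subseteq P_t$, and hence $N(P_t)\subseteq X_t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:containers}.]
For every integer $0\leq T\leq2L/\delta$ and every ordered pair of codes of length $T$, with outputs $X_1,\dots,X_T$ and $Y_1,\dots,Y_T$, consider the set
\[\bigcup_{t=1}^TX_{T+1-t}\times Y_t.\]
We put it in $\cF_\delta$ if each of its boxes has size at most $2^{L+K_1\delta}$. There are at most $2d+1\leq2^{qL\delta}$ values of $T$, so Lemma~\ref{lemma:codes} gives $|\cF_\delta|\leq2^{(4K_0+33)qL\delta}=2^{K_1qL\delta}$.

Now let $((x_1,y_1),\dots,(x_m,y_m))$ be a nonempty $\delta$-reduced blue sequence. Call an index $j$ \textit{regular} if $x_j\in S(B_j)$ and $y_j\in S(A_j)$. The set $N(\{x_1,\dots,x_m\})$ is nonempty, since it contains $y_m$. By (\ref{eq:cut}), there are therefore at most $2qL$ indices $j$ for which $x_j$ cuts $B_j$. Reading the sequence backwards, we see in the same way that there are at most $2qL$ indices for which $y_j$ cuts $A_j$. So, all but at most $4qL$ indices are regular.

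If $j$ is regular, then the $j$-th term belongs to all three sets of Definition~\ref{def:reduced}. Since it is not $\delta$-predictable,
\begin{equation}\label{eq:regular}
|A_j||B_j|>2^{L-\delta},\qquad|S(B_j)||B_j|>2^{L-\delta},\qquad|S(A_j)||A_j|>2^{L-\delta}.
\end{equation}

Partition the regular indices into nonempty classes according to the value of $\lfloor\delta^{-1}\log|B_j|\rfloor$. This gives $T\leq L/\delta+1\leq2L/\delta$ classes. As the sets $B_j$ decrease, we can number the classes so that their smallest elements $a_t$ and largest elements $b_t$ satisfy $a_1\leq b_1<a_2\leq\dots<a_T\leq b_T$. The indices $a_t$ and $b_t$ are in the same class, so
\begin{equation}\label{eq:product}
|A_{a_t}||B_{b_t}|\geq2^{-\delta}|A_{a_t}||B_{a_t}|>2^{L-2\delta}.
\end{equation}

By (\ref{eq:regular}), Lemma~\ref{lemma:chain} applies to both of the chains $B_{b_T}\subseteq\dots\subseteq B_{b_1}$ and $A_{a_1}\subseteq\dots\subseteq A_{a_T}$. We obtain two codes, whose outputs satisfy $N(B_{b_t})\subseteq X_{T+1-t}$ and $N(A_{a_t})\subseteq Y_t$. Moreover, by (\ref{eq:product}),
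\[|X_{T+1-t}||Y_t|\leq\frac{2^{2L+(2K_0+8)\delta}}{|B_{b_t}||A_{a_t}|}\leq2^{L+(2K_0+10)\delta}\leq2^{L+K_1\delta}.\]
Thus, these two codes define a member of $\cF_\delta$.

If $a_t<j<b_t$, then the definitions of $B_{b_t}$ and $A_{a_t}$ give $x_j\in N(B_{b_t})$ and $y_j\in N(A_{a_t})$. So, the $j$-th term belongs to the box $X_{T+1-t}\times Y_t$. The container can therefore miss only the terms with irregular indices and those with indices $a_t$ or $b_t$. There are at most $4qL+2T\leq5qL$ such terms.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

For large $C$ and $\ell\geq\log C$, the quantity $R(\ell,C\ell)^{1/\ell}$ is now known to lie between constant multiples of $C/(\log C\log\log C)$ and $C$. By analogy with the case of fixed $\ell$, it is natural to ask whether its order is $C/\log C$ for large $\ell$.

We expect that removing the factor $\log\log C$ requires a different coloring, for the following heuristic reason. Take $n=2^{L-6d}$, and build a blue clique from the end, adding at each step a group of vertices that share the same vector $y$. After $s$ steps, a fraction $2^{-\Theta(s/q)}$ of the vectors $x$ is still admissible. The next group can then be expected to have about $L/(d+s/q)$ vertices, up to a constant factor. Summing over $s$ up to a small multiple of $qL$ suggests blue cliques of order $qL\log(L/d)=qL\log\log q$, matching Proposition~\ref{prop:blue}.

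It would also be very interesting to improve the base $2^{1-1/(2C)}$ for $C$ close to $1$. At $C=1$, the expression $q^{1-C_q/(2C)}$ exceeds $\sqrt2$ when $q$ is a real number slightly smaller than $2$. We do not know of any construction that could play the role of such a field.

\appendix

\section{Proofs of Preliminaries}\label{sec:appendix_1}

\begin{proof}[Proof of Lemma~\ref{lemma:fourier}.]
We may assume that $B$ is nonempty. Let $\psi$ be a nontrivial additive character of $\bF_q$, and put $f(\xi)=|B|^{-1}\sum_{y\in B}\psi(\langle\xi,y\rangle)$. Orthogonality of characters gives
\[\frac{|B\cap x^\perp|}{|B|}=\frac1q\Big(1+\sum_{t\in\bF_q\setminus\{0\}}f(tx)\Big),\qquad\sum_{\xi\in V}|f(\xi)|^2=\frac{2^L}{|B|},\qquad\sum_{\xi\in V}|f(\xi)|^4=\frac{2^LE(B)}{|B|^4}.\]
If $x\in S_\eta(B)$, the first identity shows that $\sum_{t\neq0}|f(tx)|>\eta$. By H\"older's inequality, $\sum_{t\neq0}|f(tx)|^s\geq\eta^sq^{1-s}$ for $s\in\{2,4\}$. We sum this over $x\in S_\eta(B)$. Each $\xi$ can be written as $tx$ with $t\neq0$ in fewer than $q$ ways, so
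\[\sum_{\xi\in V}|f(\xi)|^s\geq(\eta/q)^s|S_\eta(B)|.\]
Taking $s=2$ gives the first claim, and taking $s=4$ and $\eta=1/2$ gives the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:structure}.]
Put $M=2^{7\delta}$. Since $16q^42^\delta\leq q^62^\delta\leq M$, Lemma~\ref{lemma:fourier} gives $E(B)\geq|B|^3/M$. Let $B'\subseteq B$ be the set provided by Theorem~\ref{thm:bsg}. In characteristic two we have $B'+B'=B'-B'$. By Theorem~\ref{thm:pfr}, $B'$ is thus covered by at most $2M^{12c_1}$ cosets, each of size at most $|B'|\leq|B|$. One of them contains at least $M^{-13c_1-1}|B|$ elements of $B$, so we may take $K_0=\lceil7(13c_1+1)\rceil$.
\end{proof}

\section{Explicit bounds for every \texorpdfstring{$C$}{C}}\label{sec:appendix_2}

In this appendix we prove Theorem~\ref{thm:explicit}. Here $q$ is any fixed prime power, there is no restriction on the length of blue sequences, and the only tool needed is the first part of Lemma~\ref{lemma:fourier}. The counting scheme is that of \cite{AR05,Bra26}, except that we keep track of the size of the candidate set at every step.

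\begin{proposition}\label{prop:first_moment}
Let $\eta\in(0,1)$ and $\lambda=-\log(1-(1-\eta)/q)$. The number of blue sequences of length $k$ is at most
\[(2q^2\eta^{-2})^k\,2^{Lk+(L+\lambda/2)^2/(2\lambda)}.\]
\end{proposition}
\begin{proof}
As before, let $B_j=N(\{x_i:i<j\})$. There are $2^k$ choices for the set $J=\{j:x_j\notin S_\eta(B_j)\}$. Fix $J$, let $g=|J|$, and choose the terms in order. If $j\notin J$, then the $j$-th term belongs to $S_\eta(B_j)\times B_j$, so it has at most $q^2\eta^{-2}2^L$ possible values by Lemma~\ref{lemma:fourier}. If $j\in J$, then $|B_j\setminus x_j^\perp|\leq2^{-\lambda}|B_j|$. Hence, if $j$ is the $i$-th element of $J$, then $|B_j|\leq2^{L-(i-1)\lambda}$, and the $j$-th term has at most $2^{2L-(i-1)\lambda}$ possible values. The number of sequences with this set $J$ is therefore at most
\[(q^2\eta^{-2})^k\,2^{Lk+gL-\lambda g(g-1)/2}.\]
It remains to note that $g(L+\lambda/2)-\lambda g^2/2\leq(L+\lambda/2)^2/(2\lambda)$ for all real $g$.
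\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}.]
Fix $\eta\in(0,1)$, and let $d=\ell-1$ and $k=\lceil C\ell\rceil$. The coloring $\chi(n,d,q)$ has no red $K_\ell$. By (\ref{eq:appear}) and Proposition~\ref{prop:first_moment}, the probability that it has a blue $K_k$ is at most
\[\Big(n\,2^{-L+L^2/(2\lambda k)+O(1)}\Big)^k,\]
where the implied constant depends only on $q$ and $\eta$. This is less than $1$ whenever $\log n\leq L-L^2/(2\lambda k)-O(1)$, with a suitable constant. Consequently,
\[\liminf_{\ell\to\infty}\frac{\log R(\ell,C\ell)}{\ell}\geq\Big(1-\frac{\log q}{2\lambda C}\Big)\log q.\]
As $\eta\to0$ we have $(\log q)/\lambda\to C_q$, which proves the first statement.

For the second statement, write $p=p_C<1/2$ and let $q$ be the largest prime power smaller than $1/p$. Put $a=\ln q$ and $t=\ln(1/p)-a$. There is a power of two in $(q,2q]$, so $0<t\leq\ln2$. Since $-s^{-1}\ln(1-s)$ is increasing on $(0,1)$ and $pq=e^{-t}$, we have
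\[\frac{C_q}{C}=\frac{a}{a+t}\cdot\frac{\ln(1-p)}{\ln(1-1/q)}\leq\frac{ae^{-t}}{a+t}.\]
The desired inequality $q^{1-C_q/(2C)}>p^{-1/2}$ is equivalent to $a(1-C_q/C)>t$. By the previous display, it holds whenever
\begin{equation}\label{eq:compare}
a^2>\frac{t^2}{1-e^{-t}}.
\end{equation}
The right-hand side increases with $t$, so it is at most $2(\ln2)^2<(\ln3)^2$. This settles the case $q\geq3$. If $q=2$ and $t\leq0.38$, then the right-hand side is less than $0.46<(\ln2)^2$, and (\ref{eq:compare}) holds again. Finally, if $q=2$ and $t>0.38$, then $1/3\leq p<0.342$. In this case $C>2.5$, and so $2^{1-1/(2C)}>2^{4/5}>\sqrt3\geq p^{-1/2}$.
\end{proof}

\end{document}
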